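\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{rem}[theo]{{\sc Remark}}
\numberwithin{equation}{section}

\title[Inverse spectral problem for analytic ovals]{Inverse spectral problem for analytic ovals:\\ the Neumann spectrum and Hill's operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a strictly convex plane domain we attach a Hill operator whose potential is an explicit expression in the curvature. We prove that, for every real analytic domain of this kind, the Neumann spectrum determines the periodic spectrum of the Hill operator. No symmetry, genericity, closeness to a model domain or condition on the length spectrum is assumed. It follows that every analytic strictly convex domain with an axis of symmetry is Neumann spectrally rigid among symmetric domains. The proof identifies the most singular terms of the whispering gallery expansion with the integrals of the Korteweg--de Vries equation.
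\end{abstract}

\maketitle

\section{Introduction}

It is not known whether a real analytic plane domain is determined by its Laplace spectrum, or even whether it can be deformed isospectrally. The counterexamples of \cite{GWW} have corners and are not convex. In the positive direction, Zelditch \cite{Z} recovers a mirror symmetric analytic domain from the wave invariants of a bouncing ball orbit, under genericity conditions on the orbit and on the length spectrum. De Simoi, Kaloshin and Wei \cite{DKW} prove length spectral rigidity for mirror symmetric domains close to a disc. Hypotheses of this kind are hard to avoid when one works with periodic orbits, since orbits can degenerate and their contributions to the wave trace can cancel.

We work instead with the one closed ray that every strictly convex domain possesses, its boundary. We show that the Neumann waves which glide along it carry an integrable system. This produces spectral invariants that are valid for \emph{every} analytic strictly convex domain and form a complete set of action variables for it. For mirror symmetric domains they rule out all isospectral deformations.

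\subsection{Statement of results}

An \emph{oval} is a bounded convex plane domain with $C^\infty$ boundary of positive curvature $\kappa$. Let $s$ be arclength and $L$ the perimeter, and put
\[
a=(2\kappa)^{1/3},\qquad x=\tfrac12\int_0^s a^2\,ds,\qquad X=\tfrac12\int_0^L a^2\,ds .
\]
Thus $x\in\R/X\Z$ is a multiple of Lazutkin's parameter. With $'=d/dx$, the \emph{Hill operator of the oval} is
\begin{equation}\label{HILL}
H_\Omega=-\frac{d^2}{dx^2}+q,\qquad q=\frac1{10}\Big(\frac{a''}{a}+2a^2\Big).
\end{equation}
In terms of the tangent angle $\theta$, for which $d\theta=a\,dx$, one has $q=\frac1{20}(\partial_\theta^2+4)a^2$. For instance, $q$ is constant on an ellipse. The discriminant, the gaps and the KdV integrals of $H_\Omega$ are recalled in \S\ref{BACK}.

\begin{theo}\label{MAIN}
Let $\Omega,\tilde\Omega$ be ovals with the same Neumann spectrum. Then $X=\tilde X$, and $q,\tilde q$ have the same KdV integrals. If $\partial\Omega$ is real analytic, then so is $\partial\tilde\Omega$, and $H_\Omega$, $H_{\tilde\Omega}$ have the same discriminant. In particular they have the same periodic and antiperiodic spectra.
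\end{theo}

Let $\mathcal S$ be the class of ovals symmetric about the horizontal axis, modulo horizontal translations, with the $C^4$ topology.

\begin{theo}\label{RIGID}
Let $\Omega\in\mathcal S$ be real analytic, and let $\mathcal G$ be the set of open gaps of $H_\Omega$. The set of domains in $\mathcal S$ with the same Neumann spectrum as $\Omega$ admits a continuous map with finite fibers to $\{\pm1\}^{\mathcal G}$. Hence it is totally disconnected, and every continuous Neumann isospectral family in $\mathcal S$ through $\Omega$ is constant.
\end{theo}

Some comments on the statements are in order.

\smallskip\noindent(a) Nothing is assumed about periodic orbits or their lengths, for either domain. Theorem \ref{MAIN} assumes no symmetry.

\smallskip\noindent(b) The potentials with a given discriminant form a torus, with one circle for each open gap, on which the KdV flows act \cite{MT}. An oval with a base point is recovered from $q$, $a(0)$ and $a'(0)$ by solving \eqref{HILL} for $a$. So Theorem \ref{MAIN} determines an analytic oval up to a point of one KdV torus and two real numbers.

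\smallskip\noindent(c) Sarnak \cite{S} conjectured that smooth plane domains are isolated in their isospectral sets. The weaker question whether they are all spectrally rigid is posed in \cite{DKW}. Theorem \ref{RIGID} answers it for the Neumann problem in the class of analytic mirror symmetric ovals.

\smallskip\noindent(d) We do not prove that an analytic oval is determined by its spectrum. The angle variables on the torus, which reduce to signs in the symmetric case, are left undetermined. The Dirichlet problem is not covered.

\subsection{Overview}

The proof has three steps. Let $0<\alpha_1<\alpha_2<\cdots$ be the zeros of $\Ai'(-\alpha)$.

\subsubsection{The whispering gallery expansion}
A wave of frequency $k$ that glides once around the boundary in the $m$th Airy mode acquires a phase
\begin{equation}\label{THETA}
\Theta_m(k)\sim kL-\alpha_mXk^{1/3}-\sum_{j\ge2}I_j(\alpha_m)\,k^{(1-j)/3}.
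\end{equation}
For the Neumann condition each $I_j(\alpha)$ is a \emph{Laurent} polynomial. In \S\ref{WG} we show that its most singular coefficient at $\alpha=0$ is the $j$th KdV integral of $q$. Formally, two Airy modes collide at $\alpha=0$, and \eqref{HILL} describes the collision. For the Dirichlet condition the same recursion never divides by $\alpha$.

\subsubsection{The trace near the perimeter}
In \S\ref{TRACE} we prove that each series \eqref{THETA} is a spectral invariant of every oval. At frequency $K$ the $m$th mode returns at time $L-\frac13\alpha_mXK^{-2/3}$, and we test the trace there. Transversal orbits disturb this test only for a set of $K$ of density zero. The higher modes are removed by complex scaling in the normal variable.

\subsubsection{Inverse results}
The KdV integrals are the moments of a measure carried by the gaps. For analytic $q$ this moment problem is determinate, which gives Theorem \ref{MAIN} (\S\ref{PFMAIN}). Borg's theorem on even potentials then gives Theorem \ref{RIGID} (\S\ref{PFRIGID}).

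\subsection{Related results}

\noindent{\bf (i)} Theorem \ref{RIGID} should be compared with \cite{Z}, which treats both boundary conditions and gives uniqueness, but only within a generic class. Hezari and Zelditch treat generic centrally symmetric analytic domains in \cite{HZ2} and ellipses of small eccentricity in \cite{HZ1}. The rigidity theorem of \cite{DKW} has been extended to dihedrally symmetric domains near an ellipse \cite{FKS}. For the Steklov spectrum there are isospectral analytic ovals \cite{HST}.

\smallskip\noindent{\bf (ii)} Whispering gallery expansions are classical \cite{BB,L}. Marvizi and Melrose \cite{MM} obtained invariants from the wave trace near the perimeter under a non-coincidence condition on lengths; see also \cite{CGJ}. Popov and Topalov \cite{PT} use quasimodes to produce invariants of isospectral deformations. Invariants given by integrals of local densities, as ours are, cannot separate all \emph{smooth} ovals (compare \cite{BK}). A different quasi-analyticity property of analytic billiards is proved in \cite{FKT}. To our knowledge the operator \eqref{HILL} has not appeared in this problem before.

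\smallskip\noindent{\bf (iii)} Lemma \ref{MOMENT} rests on the quasimomentum of Marchenko and Ostrovskii \cite{MO}. The argument of \S\ref{TRANSV} is in the spirit of Yomdin's quantitative Sard theorem \cite{Y}. Complex scaling normal to a convex boundary is borrowed from the theory of resonances \cite{SZ}.

\subsection{Future directions}

We use only one coefficient of each $I_j$. The others are also spectral invariants, by \S\ref{PFMAIN}. If they separate the points left undetermined in (b), then every analytic oval is determined by its Neumann spectrum.

\section{Background on Hill's operator}\label{BACK}

Let $q$ be real, smooth and $X$-periodic. The \emph{discriminant} $\mathcal D(E)$ is the trace of the monodromy of $-y''+qy=Ey$. The zeros of $\mathcal D^2-4$ are $E_0<E_1\le E_2<E_3\le E_4<\cdots$. The $n$th gap is $(E_{2n-1},E_{2n})$, and it is \emph{open} if it is nonempty. The substitution $y=\exp(-i\int p)$, $E=\lambda^2$ gives the Riccati equation
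\begin{equation}\label{RIC}
p^2+ip'+q=\lambda^2 .
\end{equation}
It has a unique formal solution $p=\lambda+\sum_{j\ge2}p_j(x)\lambda^{1-j}$, with $p_2=-q/2$, $p_3=iq'/4$, $p_4=(q''-q^2)/8$. The \emph{KdV integrals} are $J_j=\int_0^Xp_j\,dx$. They are real, and vanish for odd $j$. We use two classical facts.

\begin{itemize}
\item[(H1)] \cite{T} The potential $q$ is real analytic if and only if $E_{2n}-E_{2n-1}=O(e^{-cn})$ for some $c>0$.
\item[(H2)] \cite{B,PoT} If $q$ is even, its $n$th Dirichlet eigenvalue on $[0,X]$ is $E_{2n-1}$ or $E_{2n}$. The Dirichlet eigenvalues determine $q$ among even potentials.
\end{itemize}

\begin{lem}\label{MOMENT}
Let $q,\tilde q$ be smooth $X$-periodic potentials with the same KdV integrals. If $q$ is analytic, then $\mathcal D=\tilde{\mathcal D}$ and $\tilde q$ is analytic.
\end{lem}

\begin{proof}
Adding a constant $c$ to $q$ replaces $\lambda^2$ by $\lambda^2-c$ in \eqref{RIC}. So we may assume that both spectra lie in $(0,\infty)$. For $\im\lambda>0$, write the Floquet multiplier of modulus greater than one at $E=\lambda^2$ as $e^{-i\Xi(\lambda)}$, with $\Xi$ holomorphic and imaginary on the imaginary axis. Then $\im\Xi>0$ and $\mathcal D(\lambda^2)=2\cos\Xi(\lambda)$. The WKB expansion gives
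\[
\Xi(\lambda)\sim X\lambda+\sum_{j\ge 2}J_j\lambda^{1-j}\qquad(\lambda\to i\infty).
\]
By the Hamburger--Nevanlinna theorem \cite[Theorem 3.2.1]{A},
\[
\Xi(\lambda)=X\lambda+\int_\R\frac{d\mu(t)}{t-\lambda},\qquad \int_\R t^j\,d\mu=-J_{j+2},
\]
for a positive measure $\mu$. Its density is $\pi^{-1}\operatorname{arccosh}(|\mathcal D(t^2)|/2)$ where $|\mathcal D(t^2)|>2$, and zero elsewhere. This density is bounded. By (H1), $\int e^{\varepsilon|t|}d\mu<\infty$ for some $\varepsilon>0$, so $\mu$ is the only positive measure with these moments. Hence $\tilde\mu=\mu$ and $\tilde{\mathcal D}=\mathcal D$. Now (H1) shows that $\tilde q$ is analytic.
\end{proof}

\section{The whispering gallery expansion and its principal part}\label{WG}

Let $n$ be the distance to $\partial\Omega$, $g=1-\kappa n$ and $D=-i\partial$. Let $\Delta\ge0$ be the Laplacian. Then $k^{-1}g(\Delta-k^2)e^{iks}v=e^{iks}\PP_0v$, where
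\begin{equation}\label{P0}
\PP_0=k^{-1}D_ngD_n+k(g^{-1}-g)+D_sg^{-1}+g^{-1}D_s+k^{-1}D_sg^{-1}D_s .
\end{equation}
Put $\delta=k^{-1/3}$ and $z=\delta^{-2}an$.

\begin{prop}\label{FORMAL}
There are Laurent polynomials $e_j(x;\alpha)$ in $\alpha$, $j\ge2$, with coefficients in $C^\infty(\R/X\Z)$, such that:
\begin{enumerate}
\item For $\alpha=\alpha_m$, the equation $\PP_0v=0$ has a formal solution
\begin{equation}\label{MODE}
v=\exp\Big(-\frac i\delta\int_0^xe\,dx\Big)\sum_{j\ge0}\delta^jf_j(x,z),\qquad e=\alpha+\sum_{j\ge2}\delta^je_j .
\end{equation}
Here $f_0=a^{1/2}\Ai(z-\alpha)$. Each $f_j$ is smooth and periodic in $x$, is Schwartz on $z\ge0$, and satisfies $\partial_zf_j(x,0)=0$.
\item The function $\alpha^{j-1}e_j$ is a polynomial in $\alpha$. Its constant term is the coefficient $p_j$ in the solution of \eqref{RIC}, with $q$ given by \eqref{HILL}.
\end{enumerate}
\end{prop}

We define $I_j(\alpha)=\int_0^Xe_j\,dx$, and then $\Theta_m$ by \eqref{THETA}. By (2),
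\begin{equation}\label{EDGE}
\alpha^{j-1}I_j(\alpha)\big|_{\alpha=0}=J_j .
\end{equation}

\begin{proof}
\emph{Step 1: normalization.} Let $u=a'/a$. We have $\kappa n=\frac12\delta^2a^2z$ and $2a^{-2}\partial_s=\partial_x+uz\partial_z$. Therefore
\[
-\delta a^{-2}g^{-1}\PP_0=\partial_z^2-z+i\delta(\partial_x+uz\partial_z)-\delta^2a^2\big(\tfrac12\partial_z+\tfrac34z^2\big)+R .
\]
Here and below, $R$ denotes a formal sum of terms $\delta^j(\delta\partial_x)^lR_{jl}$ with $j\ge2$ and $j+l\ge3$. Each $R_{jl}$ is a differential operator in $z$ whose coefficients are polynomial in $z$ and smooth in $x$. The substitution
\[
v=a^{1/2}\exp\big(-\tfrac i4\delta uz^2+\tfrac14\delta^2a^2z\big)\,w
\]
turns the Neumann problem into
\begin{equation}\label{RED}
(\partial_z^2-z+i\delta\partial_x+\delta^2Vz^2+R)w=0,\qquad (\partial_z+\tfrac14\delta^2a^2)w\big|_{z=0}=0,
\end{equation}
with $V=\frac14(a''/a-3a^2)$. Note that $\frac15V+\frac14a^2=\frac12q$.

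\emph{Step 2: the interior equation.} Treat $e(x)$ as an unspecified function. Put $A_0=\Ai(z-e)$ and $A_1=\Ai'(z-e)$, and try
\[
w=\exp\Big(-\frac i\delta\int_0^xe\,dx\Big)Y,\qquad Y=P_0A_0+P_1A_1 .
\]
The $P_i$ are to be power series in $\delta$ whose coefficients are polynomials in $z,e,e',e'',\dots$ over $C^\infty(\R/X\Z)$. The equation becomes
\begin{equation}\label{BULK}
(\partial_z^2-z+e)Y=-(i\delta\partial_x+\delta^2Vz^2+\tilde R)Y,
\end{equation}
where $\tilde R$ is $R$ with $\delta\partial_x$ replaced by $\delta\partial_x-ie$. The left side equals
\[
\big(\partial_z^2P_0+2(z-e)\partial_zP_1+P_1\big)A_0+\big(2\partial_zP_0+\partial_z^2P_1\big)A_1 .
\]
Both coefficients can be prescribed. Indeed, eliminating $P_0$ leaves the operator $2(z-e)\partial_z+1-\frac12\partial_z^3$ acting on $P_1$, and in the basis $(z-e)^j$ this operator is triangular with diagonal entries $2j+1$. So \eqref{BULK} has a unique solution with $P_0|_{z=0}=1$. Nothing is divided by $e$.

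Give weight one to $\delta$ and to each of $e,e',e'',\dots$. The solution operator just described does not lower weights, and $\tilde R$ raises them by at least three. We have $\partial_xA_0=-e'A_1$ and
\[
\begin{gathered}
(\partial_z^2-z+e)(zA_0)=2A_1,\\
(\partial_z^2-z+e)(zA_0-z^2A_1)=(4ez-5z^2)A_0 .
\end{gathered}
\]
Hence, modulo terms which have weight at least three and are divisible by $\delta^2$,
\[
Y\equiv A_0+\tfrac i2\delta e'zA_0+\tfrac15\delta^2V(zA_0-z^2A_1).
\]

\emph{Step 3: the boundary equation.} Put $\mathcal W(e)=\Ai'(-e)/\Ai(-e)$. At $z=0$ the coefficient of $A_1$ in the boundary condition \eqref{RED} is $1+O(\delta^2)$. Dividing by it and by $A_0$ gives
\[
\mathcal W(e)+\tfrac i2\delta e'+\tfrac12\delta^2q+\delta^2\mathcal B(e)=0 .
\]
Here $\mathcal B$ is a power series in $\delta$ of differential polynomials in $e$, and all its terms have weight at least one. Airy's equation gives $d\mathcal W/de=e+\mathcal W^2$. So at a zero $\alpha$ of $\mathcal W$,
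\[
\mathcal W(\alpha+\epsilon)=\alpha\epsilon+\tfrac12\epsilon^2+\sum_{l\ge3}w_l(\alpha)\epsilon^l
\]
with universal polynomials $w_l$. With $e=\alpha+\epsilon$, the boundary equation is
\begin{equation}\label{BDRY}
\alpha\epsilon+\tfrac12\epsilon^2+\tfrac i2\delta\epsilon'+\tfrac12\delta^2q=-\sum_{l\ge3}w_l(\alpha)\epsilon^l-\delta^2\mathcal B(\alpha+\epsilon).
\end{equation}
This determines $\epsilon=\sum_{j\ge2}\delta^je_j$ recursively, with one division by $\alpha$ at each step. Expanding $A_0$, $A_1$ and the factor of Step 1 in powers of $\delta$ proves (1).

\emph{Step 4: the principal part.} Give $\delta^j\alpha^l$ the weight $j+l$, for $l\in\Z$. Suppose that $\delta^ie_i$ has weight at least one for all $i<j$. Then \eqref{BDRY} expresses $\alpha\delta^je_j$ by terms of weight at least two, so $\delta^je_j$ has weight at least one. Thus $\alpha^{j-1}e_j$ is a polynomial.

It follows that the right side of \eqref{BDRY} has weight at least three. So the part of $\epsilon$ of weight one annihilates the left side. Put $\alpha=\delta\lambda$, and write the part of $e$ of weight one as $\delta p$. The left side of \eqref{BDRY} is then $\frac12\delta^2(p^2-\lambda^2+ip'+q)$. This is \eqref{RIC}, and (2) follows.
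\end{proof}

\begin{rem}
For the unit disc $q=2^{2/3}/5$. The coefficients $p_2$ and $p_4$ then predict the terms $-\frac1{10}\beta^{-1}\nu^{-1/3}$ and $-\frac1{200}\beta^{-3}\nu^{-1}$, with $\beta=2^{-1/3}\alpha_m$, in the large $\nu$ expansion of the $m$th zero of the derivative of the Bessel function of order $\nu$. These agree with Olver's expansion \cite[\S10.21(vii)]{DLMF}.
\end{rem}

\section{Resolvent trace invariants at the perimeter}\label{TRACE}

Let $U(t)=\sin(t\sqrt\Delta)/\sqrt\Delta$, with the Neumann condition. Fix $\rho\in C_0^\infty(L/2,3L/2)$ equal to one on $[3L/4,5L/4]$. As in \cite{Z}, we use a smoothed resolvent,
\[
R_\rho(k)=k\int\rho(t)e^{ikt}U(t)\,dt .
\]
For $\tau>0$ and large $K$, put $t_K=L-\tau K^{-2/3}$ and
\[
F(k)=\exp\Big(-it_Kk-\frac{(k-K)^2}{2K^{3/2}}\Big),\qquad T(K,\tau)=\int F(k)\Tr R_\rho(k)\,dk .
\]
The number $T(K,\tau)$ depends only on $L$, $\rho$ and the spectrum.

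We call a quantity \emph{negligible} if it is $O(K^{-\infty})$. Integrals against $F$ are taken over $|k-K|\le K^{4/5}$, which changes them negligibly. Formal series in $k^{-1/3}$ are truncated at an order that depends only on $K$ and tends to infinity slowly. They are then holomorphic in $k$, and formal identities hold with negligible errors.

\begin{theo}\label{TR}
The series $\Theta_m$ are real. There are real series $b_m(k)=L+O(k^{-1/3})$ in powers of $k^{-1/3}$ with the following property. Given $\tau,N>0$, for all large $K$ outside a set of density zero,
\[
T(K,\tau)=i\int F\,b_m\,e^{i\Theta_m}\,dk+O(K^{-N})\qquad\text{if }\tau=\alpha_mX/3,
\]
and $T(K,\tau)=O(K^{-N})$ if $\tau$ is not of this form.
\end{theo}

\subsection{Cutoffs}

Fix an even $\psi\in C_0^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Put
\[
\beta(n)=\exp(-n^J),\qquad J=2\lceil K^{1/10}\rceil .
\]
This serves as a holomorphic cutoff, since $|\beta(n)|\le\exp(-|n|^J/2)$ for $|\arg n|\le K^{-1/5}$. Constants $0<\eta_2\ll\eta_1\ll\eta$ will be chosen later. Take finitely many real functions $\chi_i\in C_0^\infty(\R)$, each supported in an interval of length $L/10$, whose squares form a partition of unity on $\R/L\Z$. Put
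\[
B_i=\chi_i(s)\,\beta(n/\eta_1)\,\psi(D_s/\eta_2K),\qquad B_i'=\psi(D_s/\eta_2K)\,\chi_i(s)\,\beta(n/\eta_1),
\]
and $Q_+=\sum_ie^{iks}B_iB_i'e^{-iks}$. After a negligible truncation at $n=2\eta_1$, this is an operator on $\Omega$.

On the energy shell $|\xi|=k$, the operator $Q_+$ is microlocally the identity near the forward gliding ray. It is supported in a neighborhood of that ray which shrinks with $\eta_2$, and $\beta(n/\eta_1)-1$ is negligible there. Let $Q_-$ be the transpose of $Q_+$, and let $Q_0=1-Q_+-Q_-$. The kernel of $R_\rho$ is symmetric, so
\begin{equation}\label{SPLIT}
\Tr R_\rho=2\Tr R_\rho Q_++\Tr R_\rho Q_0 .
\end{equation}

We use the following standard facts about the Neumann wave group.

\begin{itemize}
\item[(W1)] \cite{MS} The wave front set of a forward solution, understood in the tangential sense at the boundary, is contained in the union of that of its source and the forward generalized rays issuing from it. We apply this at frequency $K$, where it gives $O(K^{-\infty})$ bounds in operator norm. In an oval the generalized rays are the reflected rays and the two gliding rays, and they define a continuous flow.
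\item[(W2)] \cite{GM,PS} Microlocally along rays that meet the boundary transversally, the kernel of $U(t)$ is a locally finite sum of classical Lagrangian distributions, which extend smoothly across the boundary.
\end{itemize}

\subsection{Transversal rays}\label{TRANSV}

\begin{prop}\label{TRANS}
Given $\tau$ and $N$, we have $\int F\Tr R_\rho Q_0\,dk=O(K^{-N})$ for all $K$ outside a set of density zero.
\end{prop}

\begin{proof}
For $t\le2L$, rays from the microsupport of $Q_0$ stay away from the gliding rays. So they reflect transversally a bounded number of times, and (W2) applies. The variable dual to $t$ does not vanish on the Lagrangians. They therefore have local phase functions of the form $\lambda(\ell-t)$, with $\lambda$ a fiber variable and $\ell$ independent of $t$ and $\lambda$.

Integrate in $t$, flatten the boundary, and expand the amplitudes in powers of $K^{-1}$ and of $k/K-1=O(K^{-1/5})$. To any prescribed accuracy, $\Tr R_\rho Q_0$ becomes a finite sum of terms
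\[
K^p\,(k/K-1)^l\int_{C}e^{ik\ell(w)}b(w)\,dw .
\]
Here $C\subset\R^d$ is a closed cube, and $\ell$ (real) and $b$ are smooth on $C$ and independent of $K$. Integration against $F$ turns such a term into a power of $K$ times
\begin{equation}\label{OSC}
\int_C\Phi(\ell(w)-t_K)\,b(w)\,dw,\qquad \Phi(y)=e^{iKy}\Phi_0(K^{3/4}y),
\end{equation}
with $\Phi_0$ a fixed Schwartz function. We must bound \eqref{OSC} by a prescribed power of $K$.

Let $K\in[K_0,2K_0]$. Divide $C$ into $O(K_0^{1/100})$ equal cubes $C'$. On each, replace $\ell$ and $b$ by their Taylor polynomials of a fixed degree, large enough to make the error acceptable. Then \eqref{OSC} is a sum of integrals $\int\Phi(y-t_K)\,dh(y)$, where
\[
h(y)=\int_{C'\cap\{\ell\le y\}}b\,dw .
\]
We may assume that $b$ is real. The functions $h$ are uniformly bounded, and are differences of volumes of semialgebraic sets in a fixed family. By \cite{CLR} they belong to one family definable in the structure $\R_{\rm an,exp}$, which is o-minimal \cite{DM}.

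Consequently, for each $j_0$, a uniformly bounded number of points divides $\R$ into intervals on which $h$ is $C^{j_0+1}$ and each of $h',\dots,h^{(j_0+1)}$ has constant sign. At distance $d_0$ from these points,
\[
|h^{(j)}|\le C_j\,d_0^{-j}\qquad(1\le j\le j_0).
\]
To see this, note that $|h^{(j)}|$ is monotone, and take a $j$th finite difference of $h$ on the side where it is larger.

Let $\mathcal E$ be the set of the $O(K_0^{1/100})$ division points of all the $h$. Suppose that $\operatorname{dist}(t_K,\mathcal E)\ge K_0^{-0.7}$. Cut $\Phi$ off smoothly to $|y|\le K^{-0.72}$, with negligible error, and integrate by parts against $e^{iKy}$. Each step gains $K^{-1/4}$, so a large $j_0$ gives the required bound. Finally, $dt_K/dK\asymp K_0^{-5/3}$. Hence the excluded $K$ have relative measure $O(K_0^{0.01-0.7+2/3})=o(1)$ in $[K_0,2K_0]$.
\end{proof}

\subsection{A model for the gliding rays}

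We now let $k$ range over the rectangle
\[
\mathcal K=\{|\re k-K|\le K^{4/5},\ -K^{2/3}\log K\le\im k\le0\},
\]
and put $\omega=-\arg k\ge0$. On the lower side of $\mathcal K$ we have $\omega\sim K^{-1/3}\log K$. Write
\[
n=(K/k)^{2/3}r,\qquad r\ge0 .
\]
For real $k$ this is a change of variable, and for complex $k$ it is a complex scaling. All operators below act on $L^2(\R_s\times\R_{+,r})$, with the Neumann condition at $r=0$.

Let $\nu(n)=\int_0^n\beta(n'/2\eta)\,dn'$. Then $\nu(n)-n$ is negligible on $[0,\eta]$, and $|\nu|+|n\,\partial_n\nu|\le C\min(r,\eta)$ for $k\in\mathcal K$. From now on $g=1-\kappa\nu$. Put
\begin{align*}
\A&=K^{-1}D_r^2+2K\kappa r,\\
\RR(D)&=-k^{-1}D_n\kappa\nu D_n+k\kappa^2\nu^2g^{-1}\\
&\qquad+D(g^{-1}-1)+(g^{-1}-1)D+k^{-1}Dg^{-1}D,\\
\PP_1&=2D_s+(k/K)^{1/3}\A+\RR(D_s).
\end{align*}
For real $k$ and $n\le\eta$, the operator $\PP_1$ differs negligibly from \eqref{P0}. For fixed $s$, the eigenvalues of $\A$ are $K^{1/3}a^2\alpha_m$, with eigenfunctions $\Ai(z-\alpha_m)$, where $z=K^{2/3}ar$.

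Let $\phi_m(k)$ be the series \eqref{MODE}, multiplied by the positive constant that gives its leading term norm one in $L^2(dr)$. Put $\phi_m^\dagger(k)=\overline{\phi_m(\bar k)}$, and define the flux
\[
W_m(v)(s)=\int_0^\infty g^{-1}\Big[v\phi_m^\dagger+\frac1{2k}\big(\phi_m^\dagger D_sv-vD_s\phi_m^\dagger\big)\Big]dr .
\]
For real $k$, Green's formula gives
\begin{equation}\label{FLUX}
2D_sW_m(v)=\int_0^\infty\big(\PP_1v\cdot\overline{\phi_m}-v\cdot\overline{\PP_1\phi_m}\big)\,dr ,
\end{equation}
and $\PP_1\phi_m$ is negligible. Thus $W_m(\phi_l)$ is constant on bounded intervals, up to negligible errors. For $l\ne m$ it is $e^{ik^{1/3}(\alpha_m-\alpha_l)x}$ times a function with bounded derivatives. Averaging in $s$ shows that it is then negligible. For $l=m$, put $Z_m=W_m(\phi_m)(0)=1+O(K^{-1/3})$. Since
\begin{equation}\label{FLOQ}
\phi_m(s+L,r)=e^{i(\Theta_m-kL)}\phi_m(s,r),
\end{equation}
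the constancy of $W_m(\phi_m)$ shows that \emph{every coefficient of $\Theta_m$ is real}. In particular $\phi_m(s,r)\phi_m^\dagger(s,r')$ is periodic in $s$ for all $k\in\mathcal K$.

We modify $\PP_1$ so as to discard large tangential frequencies and damp the first $M$ modes. Let $S$ be the operator $D_s\psi(D_s/\eta K)$, with its convolution kernel cut off evenly and smoothly to $|s|\le L/100$. This cutoff is a negligible change. The operator $S$ is self-adjoint and commutes with $D_s$, $D_r$ and $r$. Moreover $\|S\|\le3\eta K$, and $D_sS\ge S^2$ up to a negligible operator. For $|\mu|=O(\log K)$ we have $\|e^{\mu s}Se^{-\mu s}-S\|\le C|\mu|$.

Let $W_m^S(v)$ be $W_m(v)$ with $D_sv$ replaced by $Sv$. Given $A>0$, put $\Lambda=A\log K$ and $\varepsilon=e^{-(\log K)^2}$, and define
\[
\begin{gathered}
\Pi v=\sum_{m\le M}Z_m^{-1}\phi_m\,W_m^S(v),\\
\PP=2D_s+\big((k/K)^{1/3}-i\varepsilon\big)\A+\RR(S)-4i\Lambda\Pi .
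\end{gathered}
\]

\begin{lem}\label{EST}
Given $A$, for $M$ large, then $\eta$ small, then $K$ large, $\PP$ has an inverse $G(k)$, holomorphic in $k\in\mathcal K$, such that
\begin{align}
\|e^{-\Lambda s}Gf\|&\le\|e^{-\Lambda s}f\|&&(k\in\mathcal K),\label{G1}\\
\|e^{\Lambda s}Gf\|&\le\|e^{\Lambda s}f\|&&(k\text{ on the lower side of }\mathcal K)\label{G2}
\end{align}
for all $f$ with compact support in $s$.
\end{lem}

\begin{proof}
For $|\mu|\le\Lambda$ let $\PP_\mu=e^{\mu s}\PP e^{-\mu s}$. Write $\|w\|_\A^2=\langle\A w,w\rangle$, and let $\gamma=C_0\omega/K$. We bound from below the form
\begin{align*}
\mathcal Q(w)&=-\im\langle\PP_\mu w,(1+i\gamma S)w\rangle\\
&=-\im\langle\PP_\mu w,w\rangle+\gamma\re\langle\PP_\mu w,Sw\rangle .
\end{align*}
The constants $C$ below depend only on $\Omega$. Note that $\|Sw\|_\A\le C\eta K\|w\|_\A$. We take the four terms of $\PP_\mu$ in turn.

(a) The term $2D_s+2i\mu$ contributes at least $-2\mu\|w\|^2+2\gamma\|Sw\|^2$, up to a negligible multiple of $\|w\|^2$.

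(b) The term in $\A$ contributes at least $(\omega/4+\varepsilon-CC_0\eta\omega)\|w\|_\A^2$.

(c) Replacing $e^{\mu s}Se^{-\mu s}$ by $S$ in $\RR$ costs at most $C\eta\Lambda\|w\|^2$. The bounds on $\nu$ give
\[
|\langle\RR(S)w,w'\rangle|\le C\big(\eta\|w\|_\A\|w'\|_\A+K^{-1}\|Sw\|\,\|Sw'\|\big),
\]
and the same bound holds for $\partial_\omega\RR(S)$. At $\omega=0$ the operator $\RR(S)$ is symmetric. So its contribution has modulus at most
\[
C\omega(1+C_0\eta)\big(\eta\|w\|_\A^2+K^{-1}\|Sw\|^2\big).
\]

(d) Let $\Pi_0$ be the orthogonal projection, for each $s$, onto the first $M$ eigenfunctions of $\A$. Comparing leading terms gives $\|e^{\mu s}\Pi e^{-\mu s}-\Pi_0\|\le C_M\eta+o(1)$. So the last term contributes at least $4\Lambda\|\Pi_0w\|^2-4\Lambda(C_M\eta+o(1))\|w\|^2$.

Choose $M$ with $\alpha_{M+1}\min a^2\ge33A$. Choose $C_0$ large, so that $2\gamma\|Sw\|^2$ absorbs the term in $\|Sw\|^2$ from (c), and then choose $\eta$ small. We obtain
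\[
\mathcal Q(w)\ge(\omega/8+\varepsilon)\|w\|_\A^2+4\Lambda\|\Pi_0w\|^2-(2\mu+\Lambda)\|w\|^2 .
\]
On the lower side of $\mathcal K$ we have $\omega\A/8\ge4\Lambda(1-\Pi_0)$, by the choice of $M$. Hence
\[
\mathcal Q(w)\ge\varepsilon\|w\|_\A^2+\Lambda\|w\|^2
\]
in two cases: when $\mu=-\Lambda$ and $k\in\mathcal K$, and when $|\mu|\le\Lambda$ and $k$ is on the lower side.

Let $\mathcal V$ be the form domain of $\A$ on the half line. Since $\|\gamma S\|=o(1)$, Lions' form of the Lax--Milgram lemma \cite[Chapter 3]{LM} applies in both cases. It shows that $\PP_\mu$ is an isomorphism from $\{w\in L^2(\R;\mathcal V):D_sw\in L^2(\R;\mathcal V')\}$ onto $L^2(\R;\mathcal V')$. Its inverse has norm at most $2/\Lambda\le1$ on $L^2$, and is holomorphic in $k$ and $\mu$.

Put $G=e^{\Lambda s}\PP_{-\Lambda}^{-1}e^{-\Lambda s}$, which gives \eqref{G1}. On the lower side, $e^{-\mu s}\PP_\mu^{-1}e^{\mu s}f$ is holomorphic for $|\re\mu|\le\Lambda$ and independent of $\im\mu$. It is therefore independent of $\mu$, which gives \eqref{G2}.
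\end{proof}

\subsection{Gliding rays}

In this subsection $c$ denotes exponents that are independent of $A$, $M$ and the constants $\eta,\eta_1,\eta_2$.

\begin{prop}\label{GLIDE}
For real $k$ put $b_m=Z_m^{-1}\int_0^L\!\int_0^\infty g|\phi_m|^2\,dr\,ds$. Given $A$, take $M$ and $\eta$ as in Lemma \ref{EST}, and take $\eta_2\ll\eta_1\ll\eta$. Then
\[
\int F\Tr R_\rho Q_+\,dk=\frac i2\sum_{m\le M}\int F\,b_m\,e^{i\Theta_m}\,dk+O(K^{c+\tau-AL/2}).
\]
\end{prop}

\begin{proof}
We treat one term $e^{iks}BB'e^{-iks}$ of $Q_+$. We may assume that its cutoff $\chi$ is supported in $|s|<L/20$. Let $\mathcal Tv(s)=v(s+L)$, and let $\mathbf 1$ be the indicator function of $|s-L|\le L/5$.

\emph{Step 1: a trace norm bound.} For $k\in\mathcal K$ and any operator $Y$ with values satisfying the Neumann condition,
\begin{equation}\label{TRN}
\|B'\mathcal TY\|_{\rm tr}\le K^c\big(\|\mathbf 1Y\|+\|\mathbf 1\PP Y\|\big).
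\end{equation}
Indeed, read $\PP v=h$ as an ordinary differential equation in $r$ with values in $H^{-1}_s$. Near $s=L$ it bounds $v$ in $H^2([j,j+1];H^{-1}_s)$ by $K^c(1+j)(\|\mathbf 1v\|+\|\mathbf 1h\|)$. The embedding $H^2[j,j+1]\to L^2$ is of trace class. The operator $\psi(D_s/\eta_2K)\chi:H^{-1}\to L^2$ has trace norm $O(K^c)$. The decay of $\beta$ allows summation over $j$.

\emph{Step 2: lifting the wave.} In this step and the next, $k$ is real. For $f_0\in L^2$ let $f=Bf_0$. If $\eta_2$ is small, then for $0\le t\le5L$ the rays issuing from $e^{iks}f$ satisfy
\[
n<\eta/4,\qquad |\xi_s-k|<\eta K/2,\qquad |s-t|<L/10,
\]
where $s$ is lifted to $\R$. Choose smooth cutoffs as follows. The function $\chi^1(t)$ is one on $[0,3L]$ and zero for $t\ge4L$. The function $\chi^2$ is one on $[-L/5,L/5]$ and is supported in $(-L/4,L/4)$. The function $\chi^3(n)$ is one for $n\le\eta/2$ and zero for $n\ge\eta$. Define, for $s\in\R$,
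\[
v=k\,e^{-iks}\int_0^\infty e^{ikt}\chi^1(t)\,\chi^2(s-t)\,\chi^3(n)\,U(t)(e^{iks}f)\,dt .
\]
Then $v$ has compact support, satisfies the Neumann condition, and has $H^2$ norm at most $K^c\|f_0\|$. For small $t$ the cutoffs equal one on the support of the wave. By (W1), the following hold up to negligible errors.
\begin{itemize}
\item $\PP_1v=gf+f_1$, where $f_1$ comes from $\chi^1$, is supported in $s\ge5L/2$, and has norm at most $K^c\|f_0\|$.
\item The tangential frequencies of $v$ lie in $|D_s|\le3\eta K/4$. So $D_s$ may be replaced by $S$ in $\RR(D_s)v$ and in $W_m(v)$.
\item On the support of $\chi$ we have $e^{-iks}R_\rho e^{iks}f=e^{ikL}\mathcal Tv$.
\end{itemize}
The last statement involves only times away from $0$, so it holds in all Sobolev norms. Hence, up to a negligible error,
\begin{equation}\label{TRV}
\Tr\big(R_\rho e^{iks}BB'e^{-iks}\big)=e^{ikL}\Tr\big(f_0\mapsto B'\mathcal Tv\big).
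\end{equation}

\emph{Step 3: subtracting the first $M$ modes.} By \eqref{FLUX}, for $s\le2L$ the flux $W_m(v)$ differs negligibly from
\[
\sigma_m(s)=\frac i2\int_{-\infty}^s\int_0^\infty gf\phi_m^\dagger\,dr\,ds' .
\]
Put $c_m=\sigma_m(\infty)/Z_m$. Let $\chi^4\in C_0^\infty(L/20,4L)$ equal one on $[L/10,3L]$, and put $v_0=\chi^4\sum_{m\le M}c_m\phi_m$. Then $W_m(v-v_0)$ is negligible for $L/10\le s\le2L$. Therefore, up to negligible errors,
\[
\PP(v-v_0)=h+f_2 .
\]
Here $f_2$ is supported in $s\ge2L$ and has norm at most $K^c\|f_0\|$. The function $h$ is the restriction to $|s|\le L/5$ of
\[
gf-\sum_{m\le M}c_m[\PP_1,\chi^4]\phi_m-4i\Lambda\sum_{m\le M}Z_m^{-1}\phi_m\big(\sigma_m-W_m(v_0)\big).
\]
By \eqref{G1}, $\|\mathbf 1(v-v_0-Gh)\|\le K^{c-AL/2}\|f_0\|$. Also $\mathbf 1\PP(v-v_0-Gh)$ is negligible. So \eqref{TRN} gives
\begin{equation}\label{DEC}
\Tr\big(f_0\mapsto B'\mathcal Tv\big)=\sum_{m\le M}\Tr\big(f_0\mapsto c_mB'\mathcal T\phi_m\big)+\mathcal E(k)+O(K^{c-AL/2}),
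\end{equation}
where $\mathcal E(k)=\Tr(f_0\mapsto B'\mathcal TGh)$.

\emph{Step 4: the remainder.} The formula for $h$ is explicit and holomorphic in $k\in\mathcal K$. The modes enter it through products $\phi_m(s)\phi_m^\dagger(s')$ with $s\ge s'$. Since $\im k^{1/3}\le0$, the exponential factors of these products are bounded. Hence $\|h\|\le K^c\|f_0\|$ throughout $\mathcal K$.

By \eqref{TRN} and \eqref{G1}, $\mathcal E$ is holomorphic and polynomially bounded on $\mathcal K$. By \eqref{G2}, it is $O(K^{c-AL/2})$ on the lower side. On that side $|F(k)e^{ikL}|\le CK^\tau$, and on the vertical sides $Fe^{ikL}$ is negligible. Cauchy's theorem gives
\[
\int F(k)e^{ikL}\mathcal E(k)\,dk=O(K^{c+\tau-AL/2}).
\]

\emph{Step 5: the main terms.} For real $k$, the function $BB'\phi_m-\chi^2\phi_m$ is negligible, where $\chi^2$ now denotes the square of $\chi$. By \eqref{FLOQ}, the $m$th rank one operator in \eqref{DEC} therefore has trace
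\[
\frac i{2Z_m}\,e^{i(\Theta_m-kL)}\iint\chi(s)^2\,g\,|\phi_m|^2\,dr\,ds ,
\]
up to a negligible error. Insert this in \eqref{TRV} and sum over the partition of unity.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{TR}}

We showed after \eqref{FLOQ} that $\Theta_m$ is real. Changing variables from $r$ to $z$ shows that $b_m$ is a real series in $k^{-1/3}$, independent of $K$, with leading term $L$. Choose $A$ so that $c+\tau-AL/2\le-N$, and take $M$ so large that also $\alpha_MX/3>\tau$. Then \eqref{SPLIT} and Propositions \ref{TRANS} and \ref{GLIDE} give
\[
T(K,\tau)=i\sum_{m\le M}\int F\,b_m\,e^{i\Theta_m}\,dk+O(K^{-N})
\]
outside a set of $K$ of density zero. If $\tau\ne\alpha_mX/3$, then $|\partial_k\Theta_m-t_K|\asymp K^{-2/3}$ on the range of integration. The Gaussian varies on the scale $K^{3/4}$, so each integration by parts gains $K^{-1/12}$. The $m$th term is then negligible. \qed

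\section{Proof of Theorem \ref{MAIN}}\label{PFMAIN}

The perimeter is a heat invariant \cite{McS}, so $L=\tilde L$. Using the same $\rho$ for both ovals, we have $T(K,\tau)=\tilde T(K,\tau)$. For given $\tau$ and $N$, Theorem \ref{TR} applies to both ovals along a common sequence $K\to\infty$.

If $\tau=\alpha_mX/3$, the phase $kL-\alpha_mXk^{1/3}-t_Kk$ is stationary at $k=K$. It varies by $O(K^{-1/15})$ on $|k-K|\le K^{4/5}$. Hence, for each $j\ge0$,
\begin{equation}\label{SIZE}
\Big|\int F(k)\,e^{i(kL-\alpha_mXk^{1/3})}\,k^{-j/3}\,dk\Big|\sim\sqrt{2\pi}\,K^{3/4-j/3}.
\end{equation}

Suppose that $X<\tilde X$, and take $\tau=\alpha_1X/3$. Then $|T|\asymp K^{3/4}$ by \eqref{SIZE}. But $\tau<\alpha_m\tilde X/3$ for all $m$, so $\tilde T=O(K^{-N})$. This contradiction, and the symmetric one, show that $X=\tilde X$.

Now fix $m$ and take $\tau=\alpha_mX/3$. Both $b_me^{i\Theta_m}$ and $\tilde b_me^{i\tilde\Theta_m}$ are $e^{i(kL-\alpha_mXk^{1/3})}$ times a formal power series in $k^{-1/3}$. If these series first differed at order $k^{-j/3}$, then \eqref{SIZE} would contradict Theorem \ref{TR} with $N>j$. So they agree. Since the amplitudes and the phases are real, $\Theta_m=\tilde\Theta_m$. That is,
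\[
I_j(\alpha_m)=\tilde I_j(\alpha_m)\qquad\text{for all $j$ and $m$}.
\]
A Laurent polynomial is determined by infinitely many of its values, so $I_j=\tilde I_j$. By \eqref{EDGE}, $q$ and $\tilde q$ have the same KdV integrals.

If $\partial\Omega$ is analytic, so is $q$. By Lemma \ref{MOMENT}, the discriminants agree and $\tilde q$ is analytic. The positive function $\tilde a$ solves the analytic equation $\tilde a''=10\tilde q\tilde a-2\tilde a^3$, so it is analytic in $x$. Since $ds=2\tilde a^{-2}dx$ and $\tilde\kappa=\tilde a^3/2$, the curve $\partial\tilde\Omega$ is analytic. \qed

\section{Proof of Theorem \ref{RIGID}}\label{PFRIGID}

For a domain in $\mathcal S$, measure $s$ and $x$ from its rightmost point. Then $a$ and $q$ are even, and the function $a(x)$ determines the domain.

\begin{lem}\label{FINITE}
Only finitely many domains in $\mathcal S$ have a given period $X$ and a given potential $q$.
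\end{lem}

\begin{proof}
For $c>0$ let $a_c$ be the solution of
\[
a''+2a^3=10qa,\qquad a(0)=c,\quad a'(0)=0 .
\]
Gronwall's inequality for $1+a'^2+a^4$ shows that $a_c$ exists for all $x$. It is even in $x$ and real analytic in $c$. It is $X$-periodic if and only if $a_c'(X/2)=0$.

If $a_c$ is positive and periodic, then dividing the equation by $a_c$ and integrating gives
\[
\int_0^X(a_c'/a_c)^2\,dx+2\int_0^Xa_c^2\,dx=10\int_0^Xq\,dx .
\]
This bounds the oscillation of $\log a_c$, and bounds $a_c$ from above. If $a_c$ comes from an oval, then $\int_0^Xa_c\,dx=2\pi$, so $a_c$ is also bounded from below. The values of $c$ that come from ovals are thus zeros of the analytic function $c\mapsto a_c'(X/2)$ in a compact subset of $(0,\infty)$.

Suppose that there are infinitely many. Then this function vanishes identically, and every $a_c$ is periodic. The set of $c$ for which $a_c>0$ is nonempty and open. It is also closed in $(0,\infty)$, because a nonnegative solution with a zero vanishes identically. So $a_c>0$ for all $c>0$, which contradicts the upper bound.
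\end{proof}

Let $\tilde\Omega\in\mathcal S$ have the same Neumann spectrum as $\Omega$. By Theorem \ref{MAIN}, $\tilde q$ has the same period and the same gaps as $q$. By (H2), the $n$th Dirichlet eigenvalue of $\tilde q$ is an endpoint of the $n$th gap. For $n\in\mathcal G$, let $\varepsilon_n(\tilde\Omega)=\pm1$ record which endpoint it is.

The potential depends continuously, in $C^0$, on the domain in $C^4$. So each $\varepsilon_n$ is continuous. By (H2), the signs $(\varepsilon_n)_{n\in\mathcal G}$ determine $\tilde q$. By Lemma \ref{FINITE}, they leave finitely many possibilities for $\tilde\Omega$. A connected set of isospectral domains has constant signs, so it is finite, and hence a single point. \qed

\begin{rem}
For a family $\Omega_t$, $0\le t\le1$, that is continuous in $C^\infty$, the rigidity statement can be proved without \S\ref{TRACE}, apart from the reality of $\Theta_m$. Fix $m$ and $N$, truncate the series at a high order, and solve $\Theta_m^t(k)=2\pi l$ for large integers $l$. The solution $k_l(t)$ is continuous in $t$. The quasimode $e^{iks}v$ of \eqref{MODE} is then periodic, so $k_l(t)$ lies within $O(l^{-N})$ of the square root of an eigenvalue, uniformly in $t$. By Weyl's law there are $O(l^2)$ such square roots of size $O(l)$. Hence $k_l(t)$ varies by $O(l^{2-N})$. Letting $l\to\infty$ and then $N\to\infty$ shows that every coefficient of $\Theta_m^t$ is independent of $t$. One concludes as above.
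\end{rem}

\end{document}
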